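\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{The Jeans criterion and the Vlasov--Poisson limit\\ for Newtonian point masses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ point masses in a three-dimensional periodic box, attracting each other by the exact Newtonian force, with no softening and no noise. The initial data are independent and distributed near an isothermal state. If this state is stable, we prove that the motion exists and that the mean-field description holds, with error $\sqrt{\log N/N}$, up to time $N^{2-\eta}$ for any $\eta>0$. This is far beyond the two-body relaxation time and is expected to be optimal. Past the Jeans threshold, we prove that the sampling noise grows at the rate predicted by the Vlasov equation during a time $c\log N$. Finally, on bounded time intervals we derive the nonlinear Vlasov--Poisson equation, with error $N^{-1/2}$, for perturbations of size $N^{-2/15-\eta}$ of any isothermal state. Perturbations of fixed size are not covered.
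\end{abstract}

\tableofcontents

\section{Introduction}

The Vlasov--Poisson equation is the basic model of stellar dynamics. It is meant to describe a large number of point masses that obey Newton's laws, and justifying it for the true force in three dimensions is a central open problem of kinetic theory. Gravity adds two difficulties to those of the Coulomb case. The energy is unbounded from below, so a single tight binary can heat the whole system and there is no Gibbs measure. Moreover, the motion can blow up without any collision \cite{Xia}.

For Lipschitz forces the mean-field limit goes back to \cite{BH,Dob}, and mild singularities were treated in \cite{HJ}. The duality method of Bresch, Duerinckx and Jabin \cite{BDJ} covers locally square-integrable forces, and Duerinckx and Jabin \cite{DJ2d} extended it to the two-dimensional Coulomb force. Nam and Nguyen \cite{NN} reach all forces $|x|^{-\alpha-1}$ with $\alpha<1$ in three dimensions, in the presence of a vanishing noise. They leave open the endpoint $\alpha=1$ and the removal of the noise. At the endpoint, the limit is known with a cutoff of the force \cite{LP,FP}, and, for repulsive forces, with a fixed noise \cite{FW} or monokinetic data \cite{Ser}.

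The work closest to ours is \cite{DJeq}, where Duerinckx and Jabin derive the linearized Vlasov equation around the Gibbs measure, including for the repulsive Coulomb force. Long-time stability and instability of particle approximations were studied in \cite{CR} and \cite{HKN}, for smooth or regularized forces.

In this paper we treat the endpoint force with the attractive sign, without cutoff or noise, near isothermal states. We do not solve the problem for general data.

\subsection{Newton and Vlasov equations}

Let $\TT^3=\RR^3/\mathbb Z^3$ and $\DD=\TT^3\times\RR^3$. Given $\kappa>0$, define the potential $W$ and the force $K$ by
$$
\Delta W=\kappa(\delta_0-1),\qquad \int W=0,\qquad K=-\nabla W .
$$
Thus $\widehat W(\xi)=-\kappa|\xi|^{-2}$ for $\xi\in(2\pi\mathbb Z)^3\setminus\{0\}$, and $W(x)+\kappa/(4\pi|x|)$ is smooth near the origin. The particles $z_i=(x_i,v_i)$ solve
\begin{equation}\label{newton}
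\dot x_i=v_i,\qquad \dot v_i=F_i:=\frac1{N-1}\sum_{j\ne i}K(x_i-x_j).
\end{equation}
We write $Z=(z_1,\dots,z_N)$ and $\mu_N=N^{-1}\sum_i\delta_{z_i}$. The mean-field equation is
\begin{equation}\label{VP}
D_tf:=(\partial_t+v\cdot\nabla_x+E\cdot\nabla_v)f=0,\qquad E=-\nabla\Phi,\quad \Phi=W*\rho,\quad \rho=\int f\,dv .
\end{equation}

Let $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. An \emph{isothermal state} is a smooth stationary solution
$$
f_*=\rho_*(x)M(v),\qquad \rho_*=\frac{e^{-\Phi_*}}{\int e^{-\Phi_*}},\qquad \Phi_*=W*\rho_* .
$$
The temperature has been absorbed into $\kappa$ by scaling. We call $f_*$ \emph{stable} if the second variation of the free energy is coercive, that is, if there is $\theta<1$ such that
\begin{equation}\label{stable}
-\iint W(x-y)\,(g\rho_*)(x)\,(g\rho_*)(y)\,dxdy\le\theta\int g^2\rho_*\qquad\text{whenever }\int g\rho_*=0 .
\end{equation}
The homogeneous state $f_*=M$ is stable exactly when $\kappa<4\pi^2$. This is the Jeans criterion \cite{BT}. Its dispersion function is
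\begin{equation}\label{disp}
\cD_\xi(\lambda)=1-\kappa\int_0^\infty t\,e^{-\lambda t-|\xi|^2t^2/2}\,dt ,
\end{equation}
which has a unique positive zero $\gamma_\xi$ when $0<|\xi|^2<\kappa$.

\subsection{Main results}

Below, $\psi$ is a fixed smooth function on $\DD$ that is bounded together with all its derivatives.

\begin{theorem}[Lifetime of stable states]\label{thm-life}
Let $f_*$ be a stable isothermal state, let $\eta\in(0,1)$, and let $Z(0)$ have law $f_*^{\otimes N}$. There is $C>0$ such that for $N$ large, with probability at least $1-N^{-\eta/2}$, the solution of \eqref{newton} exists on $[0,N^{2-\eta}]$ and
$$
\sup_{0\le t\le N^{2-\eta}}|\langle\mu_N(t)-f_*,\psi\rangle|\le C\sqrt{\frac{\log N}{N}} .
$$
\end{theorem}

The two-body relaxation time is of order $N/\log N$, so this interval covers almost $N$ relaxation times. Stellar dynamics predicts that three-body encounters create the first hard binary after a time of order $N^2$ \cite{Heg,BT}. We therefore expect the exponent $2$ to be optimal, although we do not prove this.

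\begin{theorem}[Jeans instability]\label{thm-jeans}
Let $\kappa>4\pi^2$, with $\kappa\ne|\xi|^2$ for all $\xi\in(2\pi\mathbb Z)^3$, and let $Z(0)$ have law $M^{\otimes N}$. There is $c>0$ such that, with probability tending to one, the solution of \eqref{newton} exists on $[0,c\log N]$ and, for all $0<|\xi|^2<\kappa$,
$$
\sup_{0\le t\le c\log N}\Big|\frac1{\sqrt N}\sum_j e^{-i\xi\cdot x_j(t)}-A_{N,\xi}\,e^{\gamma_\xi t}\Big|\le(\log N)^{1/4},
$$
where
$$
A_{N,\xi}=\frac1{\cD_\xi'(\gamma_\xi)\sqrt N}\sum_j\frac{e^{-i\xi\cdot x_j(0)}}{\gamma_\xi+i\xi\cdot v_j(0)} .
$$
\end{theorem}

By the central limit theorem, $A_{N,\xi}$ converges in law to a nondegenerate complex Gaussian. The sampling noise is thus amplified by a power of $N$, and the threshold $\kappa=4\pi^2$ in Theorem \ref{thm-life} is sharp for $f_*=M$. We follow the instability only in its linear stage.

For the last result, given a solution $f$ of \eqref{VP}, let $\phi^t_s$, $0\le s\le t$, solve the dual linearized equation
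\begin{equation}\label{dual}
D_s\phi+B_s\phi=0,\qquad \phi^t_t=\psi,\qquad B_s\phi(x')=\int_\DD K(x-x')\cdot\nabla_v\phi(z)\,f_s(z)\,dz .
\end{equation}

\begin{theorem}[Nonlinear Vlasov--Poisson limit]\label{thm-vp}
Let $f_*$ be any isothermal state, stable or not, and let $T\ge1$ and $\eta\in(0,1/6)$. Let $f_0=f_*e^{h_0}$ be a probability density, where $h_0$ is smooth with bounded derivatives and
$$
\|h_0\|_{W^{2,\infty}(\DD)}\le N^{-2/15-\eta}.
$$
Let $f$ solve \eqref{VP} with data $f_0$, and let $Z(0)$ have law $f_0^{\otimes N}$. With probability tending to one, the solution of \eqref{newton} exists on $[0,T]$ and
$$
\sup_{0\le t\le T}\big|\langle\mu_N(t)-f_t,\psi\rangle-\langle\mu_N(0)-f_0,\phi_0^t\rangle\big|\le N^{-2/3+\eta}.
$$
In particular, $\sqrt N\sup_{t\le T}|\langle\mu_N(t)-f_t,\psi\rangle|$ is bounded in probability.
\end{theorem}

For a perturbation of size $\varepsilon=N^{-1/7}$, the error $N^{-1/2}$ is much smaller than $\varepsilon^3$. The theorem therefore identifies the quadratic and cubic terms of the Vlasov--Poisson evolution. It does require $\varepsilon\to0$. Heuristically, collisions change the logarithm of the $N$-particle density by about $\varepsilon^2\log N$ per unit time, and our estimate of this change loses a power of $N$.

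\subsection{Outline of the proof}

\noindent{\bf The density along trajectories.}
Liouville's theorem and conservation of energy give an exact formula for the $N$-particle density at $Z(t)$. It equals $f_t^{\otimes N}e^{\cE_0-\cE_t-\sigma_t}$, where $\cE_t$ is the modulated energy of \cite{Ser} and $\sigma_t$ is linear in $\nabla_v\log f+v$. This is a pathwise form of the modulated free energy identity of \cite{BJW}, whose kinetic version appears in \cite{FW}. For repulsive forces, $e^{-\cE}$ has bounded moments \cite{WZ,DGR}. For gravity it is not even integrable.

\medskip
\noindent{\bf Close encounters.}
The divergence comes from bound pairs and dense clusters. We stop the motion before these form, and bound the probability of stopping by a flux, much as in classical proofs that collisions are improbable \cite{Saa}. We cannot stop at the first strong deflection, since these occur at a rate of order one. However, a pair that falls inside the distance $1/N$ keeps its internal energy, up to the tidal work of the other particles. With this constraint the Gibbs factor of the pair is integrable. Both the tidal work and triple encounters have rate about $N^{-2}$, which gives the time scale in Theorem \ref{thm-life}.

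\medskip
\noindent{\bf A kinetic corrector.}
Away from equilibrium we must also control $\sigma_t$. We integrate the singular kernel along pairs of Vlasov characteristics over a short time $\tau$. As in \cite[Lemma 6.3]{NN}, a convolution estimate shows that this integration gains regularity. At the Newtonian endpoint it loses only a logarithm. The two main errors are $\varepsilon\tau^{-1/2}$ and $\varepsilon N^{2/3}\tau^2$, and balancing them gives $\varepsilon N^{2/15}$.

\medskip
\noindent{\bf Unstable modes.}
When a mode grows, $e^{-\cE_t}$ soon exceeds every power of $N$. We then compare the particles with a small polynomial number of Vlasov solutions. One of them has almost the same unstable component as the sample, and relative to it the modulated energy stays small.

\medskip
\noindent{\bf Organization of the paper.}
Section \ref{sec-density} contains the density formula and Section \ref{sec-enc} treats close encounters. Theorem \ref{thm-life} is proved in Section \ref{sec-life}. The corrector is constructed in Section \ref{sec-corr}, and Theorems \ref{thm-jeans} and \ref{thm-vp} are proved in Section \ref{sec-final}.

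\medskip
\noindent{\bf Notations.}
We write $x_{ij}=x_i-x_j$, $v_{ij}=v_i-v_j$ and $K_{ij}=K(x_{ij})$, and $|x|$ is the distance to $0$ in $\TT^3$. We fix a smooth radial function $0\le\chi\le1$, equal to $1$ on the unit ball and supported in the ball of radius $2$. The number $N$ is always large. Constants in $\lesssim$ do not depend on $N$ or $t$, and $\lessapprox$ allows in addition a fixed power of $\log N$.

\section{The density along trajectories}\label{sec-density}

\subsection{Solutions near an isothermal state}

\begin{lemma}\label{lem-vlasov}
There is $C=C(f_*,\kappa)$ with the following property. If $f_0=f_*e^{h_0}$ is a probability density, $h_0$ is smooth with bounded derivatives, and $Ce^{CT}\|h_0\|_{W^{2,\infty}}\le1$, then \eqref{VP} has a smooth solution on $[0,T]$, and
$$
\|\log(f_t/f_*)\|_{W^{2,\infty}}\le Ce^{Ct}\|h_0\|_{W^{2,\infty}} .
$$
\end{lemma}

\begin{proof}
Set $u=\log(f/f_*)+\Phi-\Phi_*$, so that $f$ is a constant multiple of $Me^{u-\Phi}$. Since $D_t(|v|^2/2+\Phi)=\partial_t\Phi$, we have
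\begin{equation}\label{equ}
D_tu=\partial_t\Phi=\int K(x-y)\cdot J(y)\,dy,\qquad J=\int vf\,dv .
\end{equation}
Let $y(t)=\|u\|_{W^{2,\infty}}+\|\Phi-\Phi_*\|_{W^{2,\infty}}$, so that $y(0)\lesssim\|h_0\|_{W^{2,\infty}}$. The current $J$ is a multiple of $e^{-\Phi}\int vM(e^u-1)\,dv$, and $K\in L^1$. As long as $y\le1$, it follows that $\|E\|_{W^{2,\infty}}\lesssim1$ and $\|\partial_t\Phi\|_{W^{2,\infty}}\lesssim y$. Differentiating \eqref{equ} twice gives $y(t)\lesssim y(0)+\int_0^ty$, and Gr\"onwall's inequality yields the bound. Existence and higher regularity follow from the same estimates by the usual iteration.
\end{proof}

From now on $f=Me^{h}$ is a smooth solution of \eqref{VP} of mass one on $[0,T+1]$, with
\begin{equation}\label{H}
\|h_t\|_{W^{2,\infty}}\le C_0,\qquad \|a_t\|_{W^{1,\infty}}\le\varepsilon,\qquad a:=\nabla_vh=\nabla_v\log f+v .
\end{equation}
Here $C_0$ does not depend on $N$. Hence $\rho$ is bounded above and below, and $\|E\|_{W^{2,\infty}}+\|\partial_t\rho\|_\infty\lesssim1$. Unless stated otherwise, $Z(0)$ has law $f_0^{\otimes N}$.

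\subsection{Centered pair sums}

For a kernel $k(z,z')$, let $P_1k$ and $P_2k$ be its integrals against $f_t$ in the first and second variable. Set $\bar k=(1-P_1)(1-P_2)k$ and
\begin{equation}\label{defU}
\begin{aligned}
U_t[k]&=\frac1{N-1}\sum_{i\ne j}\bar k(z_i,z_j)\\
&=\frac1{N-1}\sum_{i\ne j}k(z_i,z_j)-\sum_i(P_1k+P_2k)(z_i)+NP_1P_2k .
\end{aligned}
\end{equation}
Norms of kernels are taken with respect to $f_t\otimes f_t$, and $\EE_t$ denotes integration against $f_t^{\otimes N}$. The triangle inequality and orthogonality give
\begin{equation}\label{L1L2}
\EE_t|U_t[k]|\le4N\|k\|_1,\qquad \EE_t|U_t[k]|^2\le4\|k\|_2^2 .
\end{equation}

We shall use the inequality of Gin\'e, Lata{\l}a and Zinn \cite[Corollary 3.4]{GLZ}, combined with decoupling \cite{dlPMS}. If $k$ is bounded and symmetric, then under $f_t^{\otimes N}$ the probability that $|\sum_{i\ne j}\bar k(z_i,z_j)|\ge y$ is at most
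\begin{equation}\label{glz}
C\exp\Big(-\frac1C\min\Big\{\frac{y^2}{N^2\|\bar k\|_2^2},\ \frac{y}{N\|\bar k\|_{\rm op}},\ \Big(\frac{y^2}{N\sup_z\|\bar k(z,\cdot)\|_2^2}\Big)^{1/3},\ \Big(\frac y{\|\bar k\|_\infty}\Big)^{1/2}\Big\}\Big).
\end{equation}
Here $C$ is universal and $\|\cdot\|_{\rm op}$ is the operator norm on $L^2(f_t)$.

We identify $W$ with the kernel $W(x-x')$. For a vector field $b$ on $\DD$, we write $K\cdot b$ for the kernel $K(x-x')\cdot b(z)$. Along a solution of \eqref{newton}, define
$$
\cE_t=\tfrac12U_t[W],\qquad \sigma_t=\int_0^tU_s[K\cdot a_s]\,ds .
$$

\begin{lemma}\label{lem-identity}
As long as the solution of \eqref{newton} exists,
\begin{equation}\label{identity}
f_0^{\otimes N}(Z(0))=f_t^{\otimes N}(Z(t))\exp(\cE_0-\cE_t-\sigma_t).
\end{equation}
\end{lemma}

\begin{proof}
Let $u=h+\Phi$, which satisfies \eqref{equ}. Let $H_N=\frac12\sum_i|v_i|^2+\frac1{N-1}\sum_{i<j}W(x_{ij})$ be the conserved energy. By \eqref{defU},
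$$
\log f_t^{\otimes N}-\cE_t={\rm const}-H_N+\sum_iu(z_i)-\frac N2\int\Phi\rho .
$$
The time derivative of the right-hand side is
$$
\sum_i(F_i-E(x_i))\cdot a(z_i)+\sum_i\partial_t\Phi(x_i)-N\int\rho\,\partial_t\Phi .
$$
We have $P_2(K\cdot a)=E\cdot a$. Since $\int af\,dv=J$ and $K$ is odd, we also have $P_1(K\cdot a)=-\partial_t\Phi$. The derivative is therefore $U_t[K\cdot a]$.
\end{proof}

\section{Close encounters}\label{sec-enc}

In this section we introduce a stopping time and show that close encounters rarely trigger it. Fix $\delta\in(0,1/10)$, $A\ge1$ and $m\in\{1,2\}$. Let $1\le T\le N^2$ and $1\le L\le A\log N$.

Let $\ell=N^{-3/4}$, and let $\Lambda$ and $n_0$ be large constants. We split
$$
W=W_{\rm low}+W_{\rm mid}+W_{\rm near},\qquad \widehat W_{\rm low}=\one_{|\xi|\le\Lambda}\widehat W,\qquad W_{\rm near}=\chi(\cdot/\ell)\,W,
$$
and set $Q_t=-\frac12U_t[W_{\rm low}]$. With $\zeta_t=\sqrt N(\mu_N(t)-f_t)$, a Fourier expansion gives
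\begin{equation}\label{Qbound}
-C\le Q_t\le C\max_{0<|\xi|\le\Lambda}|\langle\zeta_t,e^{-i\xi\cdot x}\rangle|^2 .
\end{equation}

A pair $\{i,j\}$ is \emph{tight} if $|x_{ij}|\le1/N$. Its internal energy is
$$
e_{ij}=e(z_i,z_j)=\tfrac14|v_{ij}|^2+\frac{W(x_{ij})}{N-1}.
$$
The initial data are \emph{admissible} if all distances exceed $2/N$ and all speeds are at most $N$. This fails with probability $O(1/N)$, and in that case we set $t_*=0$. Otherwise, let $t_*$ be the first time in $[0,T]$ at which one of the following open conditions fails, with $t_*=T$ if none does.
\begin{itemize}
\item[(a)] $|\sigma_t|<1$.
\item[(b)] All distances exceed $N^{-3}$.
\item[(c)] The tight pairs are disjoint, and there are at most $m$ of them.
\item[(d)] $\int_0^t\sum_{\{i,j\}\ {\rm tight}}|\dot e_{ij}|\,ds<1$.
\item[(e)] $|U_t[W_{\rm mid}]|<\delta\log N$, and fewer than $n_0$ pairs satisfy $|x_{ij}|\le2\ell$.
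\item[(f)] $Q_t<L$.
\end{itemize}
By (b) and conservation of energy, all speeds are $O(N^2)$ on $[0,t_*]$. In particular the solution exists up to and beyond $t_*$. We write $\EE_t^*\Psi=\EE[\one_{t<t_*}\Psi(Z(t))]$.

We assume that, whenever at most ten particles are fixed and the others are integrated against $f_t$,
\begin{equation}\label{Z}
\int e^{Q_t}\one_{Q_t<L}\prod_{l\text{ not fixed}}f_t(z_l)\,dz_l\le N^\delta .
\end{equation}
This is automatic if $L=\sqrt{\log N}$.

\begin{proposition}\label{prop-enc}
Assume \eqref{H} and \eqref{Z}. If $\Lambda$ and $n_0$ are large enough, depending on $\delta,A,\kappa,C_0$, then the probability that the data are not admissible, or that one of {\rm(b)--(e)} fails at $t_*$, is at most $N^{4\delta}(N^{-1}+TN^{-m})$.
\end{proposition}

\subsection{The stopped law}

For a constant $C_1$ depending on $\kappa$, set
$$
w(z,z')=\one_{N^{-3}\le|x-x'|\le1/N}\;\one_{e(z,z')\ge-C_1}\;e^{-|v+v'|^2/4-e(z,z')}.
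$$
This function is bounded. Put $\varphi=-W(x-x')/(N-1)\lesssim(N|x-x'|)^{-1}$ and use $e=|v-v'|^2/4-\varphi$ as the radial variable. Then for $p\in\{0,1\}$,
\begin{equation}\label{wmom}
\iint w\,(\langle v\rangle+\langle v'\rangle)^p\,dvdv'\lesssim\int_{-C_1}^\infty e^{-e}(1+|e|+\varphi)^{\frac{1+p}2}de\lesssim(N|x-x'|)^{-\frac{1+p}2}.
\end{equation}

\begin{lemma}\label{lem-density}
The law of $Z(t)$ restricted to $\{t<t_*\}$ has a density $F^*_t$ satisfying
\begin{equation}\label{density}
F_t^*(Z)\le N^{2\delta}\,e^{Q_t}\one_{Q_t<L}\prod_{\{i,j\}\ {\rm tight}}w(z_i,z_j)\prod_{l\text{ in no tight pair}}f_t(z_l).
\end{equation}
\end{lemma}

\begin{proof}
The flow preserves volume, so $F^*_t(Z(t))$ is given by \eqref{identity}. Since $N\|W_{\rm near}\|_{L^1}\lesssim N\ell^2\le1$, condition (e) gives
$$
\tfrac12U_t[W_{\rm near}]=\sum_{\{i,j\}\ {\rm tight}}\frac{W(x_{ij})}{N-1}+O(1).
$$
There is no tight pair at time zero. Using (a), (e) and $Q_0\ge-C$, we get
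$$
\cE_0-\cE_t-\sigma_t\le Q_t+\delta\log N+C-\sum_{\{i,j\}\ {\rm tight}}\frac{W(x_{ij})}{N-1}.
$$
When a pair becomes tight we have $|x_{ij}|=1/N$, so $e_{ij}\ge1-C_1$ for a suitable $C_1$. By (d), $e_{ij}\ge-C_1$ for as long as the pair stays tight. Finally, $f\lesssim M$ and
$$
\tfrac12(|v_i|^2+|v_j|^2)+\frac{W(x_{ij})}{N-1}=\tfrac14|v_i+v_j|^2+e_{ij}.
$$
This proves \eqref{density}.
\end{proof}

\begin{lemma}\label{lem-marg}
For $k\le6$,
\begin{equation}\label{marg}
\int F_t^*\,\langle v_1\rangle\,dv_1\cdots dv_k\,dz_{k+1}\cdots dz_N\lesssim N^{3\delta}\prod_{\substack{i<j\le k\\ \{i,j\}\ {\rm tight}}}\frac1{N|x_{ij}|}.
\end{equation}
Consequently, for any cubes $\Box_1,\dots,\Box_k$ of side $1/N$,
\begin{equation}\label{cubes}
\EE_t^*\big[\langle v_1\rangle\,\one_{x_1\in\Box_1,\dots,x_k\in\Box_k}\big]\lesssim N^{3\delta-3k}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $x_1,\dots,x_k$ and sum \eqref{density} over the possible sets of tight pairs. There are at most two such pairs, and they are disjoint.

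First integrate the particles $l>k$ that belong to no tight pair. By \eqref{Z} this costs $N^\delta$. Next consider a tight pair with an index larger than $k$. It can be chosen in at most $N^2$ ways, and by \eqref{wmom} its integral is $O(N^{-3})$, with or without the weight $\langle v_1\rangle$. The remaining velocity integrals are bounded using \eqref{wmom} and $f\lesssim M$. This gives \eqref{marg}.

Since the tight pairs are disjoint, the product in \eqref{marg} has bounded average on $\Box_1\times\dots\times\Box_k$, and \eqref{cubes} follows.
\end{proof}

\subsection{Flux estimates}

\begin{proof}[Proof of Proposition \ref{prop-enc}]
If a function $\Psi$ vanishes at admissible data, then the probability that the data are admissible and $\Psi(Z(t_*))\ge1$ is at most $\int_0^T\EE_t^*|\dot\Psi|\,dt$.

For (b), take $\Psi=\sum_{i<j}\chi(N^3x_{ij})$. By \eqref{marg},
$$
\EE_t^*|\dot\Psi|\lesssim N^{3\delta}N^2N^3\int_{|x|\le2N^{-3}}\frac{dx}{N|x|}\lesssim N^{3\delta-2}.
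$$

If (c) fails, then either one particle is tight with two others, or there are $m+1$ disjoint tight pairs. Let $\Psi$ be the sum, over all patterns of these two kinds, of the product of $\chi(Nx_{ij})$ over the pairs in the pattern. By \eqref{cubes}, the patterns with $k$ particles and $n$ pairs contribute $O(N^{3\delta}N^{k+1-3n})$ to $\EE^*_t|\dot\Psi|$. The two cases are $(k,n)=(3,2)$ and $(k,n)=(2m+2,m+1)$. They give $N^{3\delta-2}$ and $N^{3\delta-m}$.

For (d), the mutual force of the pair cancels in the derivative of its energy:
$$
\dot e_{ij}=\frac1{2(N-1)}\sum_{l\ne i,j}v_{ij}\cdot(K_{il}-K_{jl}).
$$
We have $|K(x)-K(y)|\lesssim|x-y|(|x|^{-3}+|y|^{-3})$ for all $x,y$. If $\{i,j\}$ is tight, then $|x_{il}|,|x_{jl}|>1/N$ by (c). Hence \eqref{cubes} gives
$$
\EE_t^*\sum_{\{i,j\}\ {\rm tight}}|\dot e_{ij}|\lesssim N\,\EE^*_t\Big[|v_{12}|\,\one_{|x_{12}|\le1/N}\frac{\one_{|x_{13}|>1/N}}{|x_{13}|^3}\Big]\lesssim N^{3\delta-2}\log N ,
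$$
and we conclude by Markov's inequality.

For (e) we use a time grid of step $N^{-7}$, which has $O(N^9)$ points. The speeds are $O(N^2)$ and $\|\nabla W_{\rm mid}\|_\infty\lesssim N^{3/2}$. So if (e) fails at $t_*$, then either at time $0$ or at a grid time $t<t_*$,
\begin{equation}\label{grid}
|U_t[W_{\rm mid}]|\ge\tfrac12\delta\log N\quad\text{or}\quad\text{at least $n_0$ pairs satisfy }|x_{ij}|\le3\ell .
\end{equation}
This event depends only on the positions. By \eqref{density} and \eqref{wmom}, the position marginal of $F_t^*$ is at most $N^{A+3}\rho_t^{\otimes N}$. It therefore suffices to show that \eqref{grid} has probability $O(N^{-A-14})$ under $\rho_t^{\otimes N}$.

The kernel $W_{\rm mid}$ is bounded in $L^2(\TT^3)$ and is $O(N^{3/4})$ in $L^\infty$. Its operator norm is at most
$$
\|\rho\|_\infty\sup_\xi|\widehat W_{\rm mid}(\xi)|\le C(\Lambda^{-2}+\ell^2),
$$
with $C$ independent of $\Lambda$. By \eqref{glz}, the first event in \eqref{grid} has probability $O(N^{-c\delta\Lambda^2})$, which is small enough for $\Lambda$ large.

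For the second event, take $n_0=2n^2$. A graph with $n_0$ edges has at least $2n$ non-isolated vertices, so it contains a forest with $n$ edges. The probability is thus at most $(CN^2\ell^3)^n=(CN^{-1/4})^n$, and we take $n\ge4(A+14)$.
\end{proof}

\section{Proof of Theorem \ref{thm-life}}\label{sec-life}

We apply Section \ref{sec-enc} with $f=f_*$, $T=N^{2-\eta}$, $m=2$ and $\delta=\eta/10$. Since $a=0$, condition (a) always holds. Choose $p>1$ with $p\theta<1$, and set $A=20/(p-1)+1$ and $L=A\log N$. Stability enters through the following bound.

\begin{lemma}\label{lem-gauss}
If at most ten particles are fixed and the others are integrated against $f_*$, the integral of $e^{pQ}\one_{Q<L}$ is $O(1)$. Moreover, $\PP(Q_0\ge L)\lesssim N^{-20}$.
\end{lemma}

\begin{proof}
As quadratic forms, $0\le-W_{\rm low}\le-W$. By \eqref{stable},
$$
-\overline{W_{\rm low}}(x,x')=\sum_{\alpha=1}^{n}\lambda_\alpha g_\alpha(x)g_\alpha(x'),\qquad 0<\lambda_\alpha\le\theta,
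$$
where the $g_\alpha$ are bounded, have mean zero, and are orthonormal in $L^2(\rho_*)$. With $Y_\alpha=N^{-1/2}\sum_ig_\alpha(x_i)$, we get
$$
Q=\frac N{2(N-1)}\sum_\alpha\lambda_\alpha Y_\alpha^2+O(1).
$$
In particular, $Q<L$ implies $|Y|\le\log N$. We bound the integral of $e^{pQ}\one_{|Y|\le\log N}$.

Let $Y'=Y+O(N^{-1/2})$ be the contribution of the particles that are not fixed, and let $p\theta<\theta'<1$. Completing the square gives
$$
e^{pQ}\one_{|Y|\le\log N}\lesssim e^{\theta'|Y'|^2/2}\one_{|Y'|\le2\log N}\lesssim\int_{|y|\le3\log N}e^{\sqrt{\theta'}\,y\cdot Y'-|y|^2/2}\,dy .
$$
By Taylor expansion, the mean of $e^{\sqrt{\theta'}y\cdot Y'}$ is at most $\exp(\theta'|y|^2/2+C|y|^3N^{-1/2})$. Since $\theta'<1$, the integral is bounded. The second claim follows from this bound, Markov's inequality, and Hoeffding's inequality for the event $|Y|>\log N$.
\end{proof}

Thus \eqref{Z} holds. By Proposition \ref{prop-enc}, the data are admissible and (b)--(e) hold at $t_*$, except with probability $2N^{-3\eta/5}$.

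Suppose that (f) fails at $t_*>0$. Then $L-1\le Q_t<L$ at the last grid time $t<t_*$. Integrate \eqref{density} over this event, using Lemma \ref{lem-gauss} and $N^2\iint w\lesssim1$. Its probability is $O(N^{2\delta}e^{-(p-1)L})=O(N^{-19})$ at each of the $O(N^9)$ grid times. Hence $t_*=T$, except with probability $O(N^{-3\eta/5})$.

It remains to bound the fluctuations. The particles in tight pairs contribute $O(1/N)$ to $\langle\mu_N,\psi\rangle$. By \eqref{density}, the others are dominated by independent samples of $f_*$, up to a total factor $N^{A+1}$. Hoeffding's inequality then gives, for $C$ large,
$$
\PP\Big(t<t_*,\ |\langle\mu_N(t)-f_*,\psi\rangle|\ge C\sqrt{\log N/N}\Big)\le N^{-11}.
$$
We sum this over the grid. By (b) all forces are $O(N^6)$, so $\langle\mu_N,\psi\rangle$ changes by $O(1/N)$ between two grid times. This proves Theorem \ref{thm-life}. \qed

\section{A kinetic corrector}\label{sec-corr}

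In this section we control $\sigma_t$ away from equilibrium. Here and in Section \ref{sec-final} we take
$$
m=1,\qquad L=\sqrt{\log N},\qquad 1\le T\le\log N,\qquad \varepsilon\le N^{-2/15}.
$$

\begin{proposition}\label{prop-corr}
Assume \eqref{H}. The probability that the data are not admissible, or that one of {\rm(a)--(e)} fails at $t_*$, is at most $N^{5\delta}(\varepsilon N^{2/15}+N^{-1})$.
\end{proposition}

\subsection{Pair sums under the stopped law}

Let $\EE_{12}$ denote integration of $z_3,\dots,z_N$ against $f_t$, and set
$$
\langle\Psi\rangle_w=N^2\iint w(z_1,z_2)\,\EE_{12}\Psi\;dz_1dz_2 .
$$
For symmetric $\Psi\ge0$, Lemma \ref{lem-density} gives
\begin{equation}\label{transfer}
\EE^*_t\Psi\le N^{3\delta}\big(\EE_t\Psi+\langle\Psi\rangle_w\big).
\end{equation}
From \eqref{wmom} we also have
\begin{equation}\label{wint}
N^2\iint w\,(\langle v\rangle+\langle v'\rangle)\lesssim\frac1N,\qquad N\iint w\,\frac{\langle v\rangle+\langle v'\rangle}{|x-x'|^2}\lesssim\log N .
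\end{equation}

\begin{lemma}\label{lem-tight}
Suppose that $\int(|k(z,z')|+|k(z',z)|)f_t(z')\,dz'\le\lambda\langle v\rangle$, and that
$$
|k(z,z')|\le\lambda(\langle v\rangle+\langle v'\rangle)|x-x'|^{-2}\qquad\text{for }|x-x'|\le1/N .
$$
Then $\langle|U_t[k]|\rangle_w\lessapprox\lambda$. Moreover, if $|b|,|\beta|\le\langle v\rangle$, then
\begin{equation}\label{zeroth}
\EE^*_t|U_t[K\cdot b]|\lesssim N^{1/3+3\delta},\qquad\EE^*_t|\langle\zeta_t,\beta\rangle|\lesssim N^{3\delta}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{defU} and the triangle inequality,
$$
\EE_{12}|U_t[k]|\lesssim\lambda\big(N+\langle v_1\rangle+\langle v_2\rangle\big)+N^{-1}\big(|k(z_1,z_2)|+|k(z_2,z_1)|\big),
$$
and \eqref{wint} gives the first claim.

Next, split $K\cdot b$ at $|x-x'|=N^{-2/3}$. Apply the first bound of \eqref{L1L2} to the inner part and the second to the outer part. This gives $\EE_t|U_t[K\cdot b]|\lesssim N^{1/3}$. Finally, $\EE_t|\langle\zeta_t,\beta\rangle|\lesssim1$ and $\EE_{12}|\langle\zeta_t,\beta\rangle|\lesssim\langle v_1\rangle+\langle v_2\rangle$. We conclude by \eqref{transfer}.
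\end{proof}

\subsection{Construction of the corrector}

Set $\tau=N^{-4/15}$, $r=N^{-13/15}$ and $R=\log N$. Define
$$
K^\flat=\big(\chi(\cdot/\tau)-\chi(\cdot/r)\big)K,\qquad k^\flat_t(z,z')=K^\flat(x-x')\cdot a_t(z)\,\chi(v/R)\chi(v'/R).
$$
Let $Z_s=(X_s,V_s)$ and $Z_s'=(X'_s,V'_s)$ be the Vlasov characteristics at time $t+s$ that start from $z$ and $z'$ at time $t$. Put
$$
q_t=\int_0^\tau\Big(1-\frac s\tau\Big)k^\flat_{t+s}(Z_s,Z'_s)\,ds,\qquad k^{\rm av}_t=\frac1\tau\int_0^\tau k^\flat_{t+s}(Z_s,Z'_s)\,ds,\qquad g_t=U_t[q_t].
$$
The derivative of $q$ along pairs of characteristics is $k^{\rm av}-k^\flat$. This derivative commutes with $P_1$ and $P_2$, because $f$ is transported. Along \eqref{newton} we therefore have
\begin{equation}\label{gdot}
\dot g=-U_t[k^\flat]+U_t[k^{\rm av}]+\cT,\qquad\cT=\sum_i(F_i-E(x_i))\cdot\nabla_{v_i}g .
\end{equation}
We estimate $q$ by means of the symmetric kernel
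$$
\Gamma(z,z')=\one_{|v|,|v'|\le3R}\int_0^\tau\big(|K^\flat|+s|\nabla K^\flat|\big)(X_s-X_s')\,ds .
$$

\begin{lemma}\label{lem-kernel}
There hold
\begin{gather}
\sup_z\int\Gamma(z,z')f_t(z')\,dz'\lessapprox\tau^2,\qquad\|\Gamma\|_\infty\lesssim N^{31/15},\qquad\iint\Gamma\,dvdv'\lessapprox\frac1{|x-x'|+r},\label{Gamma}\\
|\bar q|+|\nabla_v\bar q|+|\nabla_{v'}\bar q|\lessapprox\varepsilon(\Gamma+\tau^2),\label{qpoint}\\
\|q\|_2+\tau\|k^{\rm av}\|_2\lessapprox\varepsilon\tau^{1/2}.\label{qL2}
\end{gather}
\end{lemma}

\begin{proof}
We have $|\nabla^jK^\flat(x)|\lesssim(|x|+r)^{-2-j}\one_{|x|\le2\tau}$ for $j=0,1$. Hence $\|\Gamma\|_\infty\lesssim\tau^2r^{-3}=N^{31/15}$. Also $\|K^\flat\|_{L^1}\lesssim\tau$ and $\|\nabla K^\flat\|_{L^1}\lesssim\log N$. Since $X'_s$ has the bounded density $\rho_{t+s}$ under $f_t$, the first bound in \eqref{Gamma} follows.

For $s\le\tau$, the characteristics satisfy
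$$
|V_s-v|\lesssim s,\qquad|\partial_vV_s|\lesssim1,\qquad|\partial_vX_s-s\,{\rm Id}|\lesssim s^3 .
$$
With \eqref{H} these give $|q|+|\nabla_vq|+|\nabla_{v'}q|\lesssim\varepsilon\Gamma$, and \eqref{qpoint} follows. They also show that $v\mapsto X_s$ is injective on $\{|v|\le3R\}$, with Jacobian comparable to $s^3$. So for $\Theta\ge0$ and $|v'|\le3R$,
\begin{equation}\label{dispersive}
\int_{|v|\le3R}\Theta(X_s-X'_s)\,dv\lesssim s^{-3}\int_{|y|\le7Rs}\Theta(x-x'+y)\,dy .
\end{equation}

Let $d=|x-x'|+r$. For $s\le d/(20R)$, the integrand defining $\Gamma$ is $O(d^{-2})$. For larger $s$, its integral over the velocities is $\lessapprox s^{-2}$ by \eqref{dispersive}. Integrating in $s$ proves the last bound in \eqref{Gamma}.

For \eqref{qL2}, consider
$$
I(s,s')=\iint|k^\flat_{t+s}(Z_s,Z_s')|\,|k^\flat_{t+s'}(Z_{s'},Z'_{s'})|\,f_t(z)f_t(z')\,dzdz',\qquad s<s' .
$$
Since $f$ is transported, we may use $(Z_s,Z'_s)$ as variables. Applying \eqref{dispersive} over the time $s'-s$, and using $(|K^\flat|*|K^\flat|)(y)\lesssim|y|^{-1}$, we find
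$$
I(s,s')\lesssim\frac{\varepsilon^2}{(s'-s)^3}\int_{|y|\le7R(s'-s)}\frac{dy}{|y|}\lessapprox\frac{\varepsilon^2}{s'-s}.
$$
By the Cauchy--Schwarz inequality, we also have $I\lesssim\varepsilon^2/r$. The integral of $I$ over $0<s<s'<\tau$ is therefore $\lessapprox\varepsilon^2\tau$, which is \eqref{qL2}.
\end{proof}

\subsection{Bounds on the remainders}

\begin{lemma}\label{lem-rem}
Let $\Psi$ be any of the functions
$$
|U_t[K\cdot a-k^\flat]|,\qquad|U_t[k^{\rm av}]|,\qquad|\cT|,\qquad\min(1,|g|)\,|U_t[k^\flat]| .
$$
Then $\EE_t\Psi+\langle\Psi\rangle_w\lessapprox\varepsilon N^{2/15}$.
\end{lemma}

\begin{proof}
For the first, second and fourth functions, Lemma \ref{lem-tight} gives $\langle\Psi\rangle_w\lessapprox\varepsilon$.

\medskip
\noindent\emph{The first two functions.}
The kernel $K\cdot a-k^\flat$ is the sum of three parts. The part supported in $|x-x'|\ge\tau$ has $L^2$ norm $O(\varepsilon\tau^{-1/2})$. The part supported in $|x-x'|\le2r$ has $L^1$ norm $O(\varepsilon r)$. The part with a velocity larger than $R$ has $L^1$ norm $O(\varepsilon/N)$. Since $\tau^{-1/2}=Nr=N^{2/15}$, the bound follows from \eqref{L1L2}. For $k^{\rm av}$ we use \eqref{L1L2} and \eqref{qL2}.

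\medskip
\noindent\emph{The third function.}
Write $\Gamma_{ij}=\Gamma(z_i,z_j)$. By \eqref{qpoint},
\begin{equation}\label{Tpoint}
|\cT|\lessapprox\frac\varepsilon N\sum_{i\ne j}|F_i-E(x_i)|\,(\Gamma_{ij}+\tau^2).
\end{equation}
Split $K$ at the distance $N^{-1/3}$, and use a first moment inside and a variance outside. This gives
$$
\EE_{12}|F_1-E(x_1)|\lesssim N^{-1/3}+N^{-1}|K_{12}| .
$$
By \eqref{Gamma},
\begin{equation}\label{KGamma}
\iint|K(x-x')|\,\Gamma\,f_t(z)f_t(z')\,dzdz'\lessapprox1 .
\end{equation}
Hence $\EE_t|\cT|\lessapprox\varepsilon(N^{2/3}\tau^2+1)\lesssim\varepsilon N^{2/15}$.

For $\langle|\cT|\rangle_w$ we use the cruder consequence of \eqref{Tpoint},
$$
|\cT|\lessapprox\frac{\varepsilon}{N^2}\sum_i\sum_{j,l\ne i}(1+\Gamma_{ij})(1+|K_{il}|).
$$
There are $O(N^n)$ terms in which exactly $n$ distinct indices are larger than $2$. We bound $\EE_{12}$ of one such term.
\begin{itemize}
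\item If $n\ge2$, it is $\lessapprox1$. When $j\ne l$ we integrate one particle at a time, and when $j=l$ we use \eqref{KGamma}.
\item If $n=1$, it is $\lesssim1+\|\Gamma\|_\infty$ when $\{i,l\}\ne\{1,2\}$, and $\lesssim1+|K_{12}|$ otherwise.
\item If $n=0$, it equals $(1+\Gamma_{12})(1+|K_{12}|)$.
\end{itemize}
Therefore
$$
\EE_{12}|\cT|\lessapprox\varepsilon\big(N^{16/15}+N^{-1}|K_{12}|+N^{-2}|K_{12}|\Gamma_{12}\big).
$$
We integrate the first two terms using \eqref{wint}. For the third, since $w$ is bounded, \eqref{Gamma} gives $\iint w|K|\Gamma\lessapprox(Nr)^{-1}\le1$. Thus $\langle|\cT|\rangle_w\lessapprox\varepsilon N^{1/15}$.

\medskip
\noindent\emph{The fourth function.}
Split $k^\flat=k_<+k_>$ at $|x-x'|=N^{-2/3}$. By \eqref{L1L2}, \eqref{qL2} and the Cauchy--Schwarz inequality,
$$
\EE_t\,|g|\,|U_t[k_>]|\lessapprox\varepsilon^2\tau^{1/2}N^{1/3}.
$$
For the inner part, \eqref{defU} gives
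$$
|U_t[k_<]|\lesssim N^{-1}\sum_{i\ne j}|k_<(z_i,z_j)|+\varepsilon N^{1/3}.
$$
In $g$, bound the terms that avoid the particles $1$ and $2$ in $L^2$, and the others by \eqref{qpoint}. This gives $\EE_{12}|g|\lessapprox\varepsilon(\tau^{1/2}+N^{-1}\Gamma_{12})$. With \eqref{KGamma}, we obtain
$$
\EE_t\,|g|\,|U_t[k_<]|\lessapprox\varepsilon^2(\tau^{1/2}N^{1/3}+1).
$$
Since $\varepsilon\tau^{1/2}N^{1/3}\le N^{1/15}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-corr}]
In view of Proposition \ref{prop-enc}, only (a) remains. By \eqref{gdot},
$$
\sigma_{t_*}=g_0-g_{t_*}+\int_0^{t_*}\big(U_t[K\cdot a-k^\flat]+U_t[k^{\rm av}]+\cT\big)\,dt .
$$
By Lemma \ref{lem-rem} and \eqref{transfer}, the integral has mean absolute value $\lessapprox N^{3\delta}\varepsilon N^{2/15}$. The same holds for $g_0$, by \eqref{qL2}.

To bound $g_{t_*}$, let $\omega(y)=y^2/(1+y^2)$, so that $|\omega'(y)|\le2\min(1,|y|)$. By \eqref{gdot},
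$$
\EE\,\omega(g_{t_*})\le\EE g_0^2+2\int_0^T\EE^*_t\Big[\min(1,|g|)|U_t[k^\flat]|+|U_t[k^{\rm av}]|+|\cT|\Big]dt\lessapprox N^{3\delta}\varepsilon N^{2/15}.
$$
Markov's inequality now gives $\PP(|\sigma_{t_*}|\ge1)\lessapprox N^{3\delta}\varepsilon N^{2/15}$.
\end{proof}

\section{Proof of Theorems \ref{thm-jeans} and \ref{thm-vp}}\label{sec-final}

It remains to exclude the failure of (f). Without stability this must come from the dynamics. For a smooth function $\phi_s(z)$, equations \eqref{newton}, \eqref{VP} and \eqref{defU} give
\begin{equation}\label{fluct}
\frac d{ds}\langle\zeta_s,\phi_s\rangle=\langle\zeta_s,D_s\phi_s+B_s\phi_s\rangle+N^{-1/2}U_s[K\cdot\nabla_v\phi_s].
\end{equation}
Our test functions depend on a final time $t$. To take the supremum over $t$ we use
\begin{equation}\label{sup}
\sup_{s\le t\le T}|G(t)|\le|G(s)|+\int_s^T|G'(t)|\,dt .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-vp}]
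By Lemma \ref{lem-vlasov}, \eqref{H} holds with $\varepsilon\lesssim N^{-2/15-\eta}$. Take $\delta=\eta/10$. By Proposition \ref{prop-corr}, with probability tending to one the data are admissible and (a)--(e) hold at $t_*$.

Let $\|\phi\|_X=\|\langle v\rangle^{-1}(|\phi|+|\nabla\phi|)\|_\infty$. Transport along the characteristics is bounded on $X$. Integrating by parts in $v$ shows that $\|B_s\phi\|_{W^{1,\infty}}\lesssim\|\phi\|_X$. Hence \eqref{dual} is well posed in $X$. The function $\partial_t\phi^t_s$ solves the same equation, with final value $(v\cdot\nabla_x+E\cdot\nabla_v+B_t)\psi\in X$. Therefore $\|\phi^t_s\|_X+\|\partial_t\phi^t_s\|_X\lesssim1$.

By \eqref{fluct}, \eqref{sup} and \eqref{zeroth},
\begin{equation}\label{vperr}
\EE\sup_{t\le t_*}|\langle\zeta_t,\psi\rangle-\langle\zeta_0,\phi_0^t\rangle|\lesssim N^{-1/6+3\delta},\qquad\EE\sup_{t\le T}|\langle\zeta_0,\phi^t_0\rangle|\lesssim1 .
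\end{equation}
Apply this to $\psi=e^{-i\xi\cdot x}$ for $|\xi|\le\Lambda$. By \eqref{Qbound}, $Q_{t_*}$ is bounded in probability, so (f) holds at $t_*$ with probability tending to one. Then no condition fails, and $t_*=T$. The theorem now follows from \eqref{vperr}.
\end{proof}

For the instability we need a classical fact about the Volterra equation
\begin{equation}\label{volterra}
y(t)-\kappa\int_0^t(t-s)e^{-|\xi|^2(t-s)^2/2}y(s)\,ds=S(t),\qquad0\le t\le T .
\end{equation}

\begin{lemma}\label{lem-volterra}
Uniformly in $T$, the solution of \eqref{volterra} satisfies $|y(t)|\lesssim\|S\|_\infty$ if $|\xi|^2>\kappa$, and
$$
\Big|y(t)-\frac{e^{\gamma_\xi t}}{\cD_\xi'(\gamma_\xi)}\int_0^Te^{-\gamma_\xi s}S(s)\,ds\Big|\lesssim\|S\|_\infty\qquad\text{if }0<|\xi|^2<\kappa .
$$
\end{lemma}

\begin{proof}
For $\Re\lambda>0$,
$$
\cD_\xi(\lambda)=1-\frac\kappa{|\xi|^2}\int\frac{(\xi\cdot v)^2}{\lambda^2+(\xi\cdot v)^2}M(v)\,dv .
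$$
This is real only for real $\lambda$. On $(0,\infty)$ it has positive derivative and increases from $1-\kappa/|\xi|^2\ne0$ to $1$. By \eqref{disp}, $\Im\cD_\xi(i\omega)\ne0$ for real $\omega\neq0$. So in $\Re\lambda\ge0$ there is no zero if $|\xi|^2>\kappa$, and only the simple zero $\gamma_\xi$ if $|\xi|^2<\kappa$.

The function $\cD_\xi$ is entire, and $\cD_\xi-1=O(|\lambda|^{-2})$ in $\Re\lambda\ge-1$. We have $y=S+G*S$, where $G$ has Laplace transform $1/\cD_\xi-1$. Shifting the contour gives
$$
G(t)=\frac{e^{\gamma_\xi t}}{\cD'_\xi(\gamma_\xi)}+O(e^{-c_0t})
$$
for some $c_0>0$, with the first term absent in the stable case. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-jeans}]
Let $T=c\log N$ with $c$ small, and let $\gamma_*=\max_\xi\gamma_\xi$. Take $\delta=1/100$, and take $\Lambda$ large enough that also $\Lambda^2>\kappa$. Set
$$
S_\xi(t)=N^{-1/2}\sum_je^{-i\xi\cdot(x_j(0)+tv_j(0))},\qquad0<|\xi|\le\Lambda .
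$$
Under $M^{\otimes N}$, all moments of $S_\xi$ and $\dot S_\xi$ are bounded. By \eqref{sup} applied to $|S_\xi|^{16}$, we get $\EE\sup_{t\le T}|S_\xi|^{16}\lesssim\log N$. So, with probability tending to one,
\begin{equation}\label{Sgood}
\sup_{t\le T}|S_\xi(t)|\le(\log N)^{1/8},\qquad\int_T^\infty e^{-\gamma_\xi(s-T)}|S_\xi(s)|\,ds\le(\log N)^{1/8},
\end{equation}
where the second bound concerns the unstable modes only.

\medskip
\noindent{\bf A family of reference solutions.}
Let $f^\vartheta$ solve \eqref{VP} with data
$$
f_0^\vartheta=M(v)\Big(1+N^{-1/2}\sum_{0<|\xi|^2<\kappa}\vartheta_\xi e^{i\xi\cdot x}\Big),\qquad\vartheta_{-\xi}=\overline{\vartheta_\xi}.
$$
We let $\vartheta_\xi$ range over the points of $e^{-\gamma_*T}(\mathbb Z+i\mathbb Z)$ of modulus at most $C(\log N)^{1/8}$, and we put $\vartheta_\xi=0$ for stable modes. For $c$ small there are at most $N^{1/100}$ choices of $\vartheta$. By Lemma \ref{lem-vlasov}, again for $c$ small, $\|\log(f^\vartheta/M)\|_{W^{2,\infty}}\le\varepsilon:=N^{-2/5}$ on $[0,T+1]$.

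Fix $\vartheta$, and define $t_*$ and $\zeta$ relative to $f^\vartheta$. Take $\phi_s=e^{-i\xi\cdot(x+(t-s)v)}$ in \eqref{fluct}. A direct computation gives
$$
D_s\phi_s+B_s\phi_s=\kappa(t-s)e^{-|\xi|^2(t-s)^2/2}e^{-i\xi\cdot x}+\beta,\qquad|\beta|+|\partial_t\beta|\lessapprox\varepsilon\langle v\rangle .
$$
Hence, on $[0,t_*]$, the mode $\langle\zeta_t,e^{-i\xi\cdot x}\rangle$ solves \eqref{volterra} with source
\begin{equation}\label{source}
S_\xi(t)-\vartheta_\xi e^{-|\xi|^2t^2/2}+\mathcal R_\xi(t),
\end{equation}
where $\mathcal R_\xi(t)=\int_0^t\big(\langle\zeta_s,\beta\rangle+N^{-1/2}U_s[K\cdot\nabla_v\phi_s]\big)\,ds$. If the data have law $(f_0^\vartheta)^{\otimes N}$, then \eqref{zeroth} and \eqref{sup} give
$$
\EE\sup_{t\le t_*}|\mathcal R_\xi|\lessapprox N^{3\delta}(N^{-1/6}+\varepsilon).
$$
In particular this expectation is at most $N^{-1/8}$.

Let $\mathcal B_\vartheta$ be the set of initial data that are not admissible, or for which one of (a)--(e) fails at $t_*$, or for which $\sup_{t\le t_*}|\mathcal R_\xi|>N^{-1/16}$ for some $|\xi|\le\Lambda$. By Proposition \ref{prop-corr}, $(f_0^\vartheta)^{\otimes N}(\mathcal B_\vartheta)\lesssim N^{-1/16}$. Since $\int M^2/f_0^\vartheta\le1+C|\vartheta|^2/N$, the Cauchy--Schwarz inequality gives
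$$
M^{\otimes N}(\mathcal B_\vartheta)\lesssim N^{-1/32}e^{C|\vartheta|^2}\le N^{-1/40}.
$$
So with $M^{\otimes N}$-probability tending to one, the data satisfy \eqref{Sgood} and lie in none of the sets $\mathcal B_\vartheta$.

\medskip
\noindent{\bf Choice of the reference.}
For such data, choose $\vartheta$ in our family with
$$
\Big|\int_0^Te^{-\gamma_\xi s}\big(S_\xi(s)-\vartheta_\xi e^{-|\xi|^2s^2/2}\big)\,ds\Big|\lesssim e^{-\gamma_*T},\qquad0<|\xi|^2<\kappa .
$$
Take $c$ so small that $e^{\gamma_*T}\le N^{1/32}$. Extend $\mathcal R_\xi$ by zero after $t_*$, and apply Lemma \ref{lem-volterra} to the source \eqref{source}. This gives $|\langle\zeta_t,e^{-i\xi\cdot x}\rangle|\lesssim(\log N)^{1/8}$ for $t\le t_*$ and $|\xi|\le\Lambda$. By \eqref{Qbound}, $Q_{t_*}\lesssim(\log N)^{1/4}$. Thus (f) holds at $t_*$, and $t_*=T$.

Finally, test \eqref{VP} against the same $\phi_s$. This shows that $\sqrt N\langle f^\vartheta_t,e^{-i\xi\cdot x}\rangle$ solves \eqref{volterra} with source $\vartheta_\xi e^{-|\xi|^2t^2/2}+O(\sqrt N\varepsilon^2T^2)$. Adding this to \eqref{source}, we see that $N^{-1/2}\sum_je^{-i\xi\cdot x_j(t)}$ solves \eqref{volterra} with source $S_\xi+O(N^{-1/16})$. Since
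$$
A_{N,\xi}=\frac1{\cD'_\xi(\gamma_\xi)}\int_0^\infty e^{-\gamma_\xi s}S_\xi(s)\,ds ,
$$
Lemma \ref{lem-volterra} and \eqref{Sgood} complete the proof.
\end{proof}

\end{document}
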